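# Characterising slopes from the genus alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wakelin showed that p/q is a characterising slope for a hyperbolic knot once q exceeds an explicit function of the systole. We give bounds that involve only the genus and hold for every knot. If K has genus g ≥ 1, then p/q is characterising when |p| ≥ 2 and q ≥ max{35, 21g}, and also when q ≥ 3 and |p| ≥ 4q² + 12(q+5)g. Linear growth of the denominator bound is necessary. For a hyperbolic knot we also show that every slope with q ≥ 35 is characterising, with at most 68 exceptions for each short geodesic.

## 1. Introduction

Slopes p/q are in lowest terms with q ≥ 1, and ≅ denotes orientation-preserving homeomorphism. A slope is *characterising* for a knot K ⊂ S³ if S³_K(p/q) ≅ S³_{K′}(p/q) implies K = K′.

### Previous results

Lackenby [L2] proved that all slopes with large q are characterising for a given hyperbolic knot, and Sorya [S] proved this for every knot. McCoy [M2, M3] proved that each knot has only finitely many non-characterising slopes with q ≥ 3. These theorems give no explicit bound in general.

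Wakelin's main theorem [W] says that p/q is characterising for a hyperbolic knot K if

$$q\ \ge\ \max\Big\{35,\ \sqrt{6\sqrt3\,\big(1.9793\cdot 2\pi/\mathrm{sys}(S^3\setminus K)+28.78\big)}\Big\}.\tag{1}$$

Sorya and Wakelin [SW] extended this to all knots, using the systoles and cusp geometry of the JSJ pieces. These are the best general effective results that I know. Their thresholds are unbounded even among knots of genus one, and they give no information on slopes whose denominator is below the threshold.

### New results

**Theorem A.** Let K be any knot of genus g ≥ 1. Then p/q is characterising for K if either

* **(a)** |p| ≥ 2 and q ≥ max{35, 21g}, or
* **(b)** q ≥ 3 and |p| ≥ 4q² + 12(q+5)g.

Part (b) also holds for q = 2 if K has thin knot Floer homology (for example, if K is alternating). It holds for all q ≥ 1 if K is an L-space knot and p > 0.

So, apart from the slopes ±1/q, the non-characterising slopes with q ≥ 3 of *all* knots of genus at most g lie in one explicit finite set. In this set q = O(g) and |p| = O(g²).

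For example, every slope with |p| ≥ 2 and q ≥ 35 is characterising for every knot of genus one. By comparison, (1) tends to infinity along the twist knots, and exceeds 300 at 34 twists. Also, every integer n ≥ 72g + 4 is characterising for every L-space knot of genus g.

The slopes ±1/q must be excluded in (a): for every q, Wakelin [W] constructs genus one knots for which 1/q is not characterising. The next theorem covers these slopes too. Put

$$\epsilon(q)=\frac{1.9793\cdot2\pi}{q^2/(6\sqrt3)-28.78},$$

so that ε(q) < 0.14 for q ≥ 35.

**Theorem B.** Let K be a hyperbolic knot and q₀ ≥ 35. The number of non-characterising slopes for K with q ≥ q₀ is at most 68 times the number of simple closed geodesics of length less than ε(q₀) in S³∖K. In particular, it is less than 50000·vol(S³∖K).

Wakelin's theorem is the case in which there are no such geodesics.

The orders of growth in Theorem A are optimal, even for hyperbolic knots.

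**Theorem C.** For all large n there is a hyperbolic knot of genus at most 10n + 5 for which (25n² − 1)/n is not characterising.

I do not claim that the constants are optimal. Nor do I settle the conjecture [M3, Conjecture 1.1] that each knot has only finitely many non-integer non-characterising slopes, whose remaining case is q = 2.

### Method

Suppose two surgeries give the same manifold, with different cores c and c′. If |p| ≥ 2, then c′ has nonzero linking number with K, because it generates first homology. So a Seifert surface for K must cross the large tube around c′, and a surface of small genus has too little area to do so.

The comparison of short cores comes from [L2, W]. The area estimate adapts the pleated surface argument of Agol [A] and Lackenby [L1]. The treatment of satellite knots follows the framework of [S, SW].

## 2. Results used

Write E(K) for the exterior of K, and Δ for the distance between slopes.

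**(T1)** Every slope is characterising for the unknot [KMOS]. Every non-integer slope is characterising for a composite knot [S].

**(T2)** A homeomorphism between exteriors of nontrivial knots preserves meridians. If it preserves orientation, the knots are equal [GL]. If K is nontrivial and S³_K(r) ≅ S³_K(r′), then r′ = ±r [NW].

**(T3)** Each JSJ piece of a nontrivial knot exterior is hyperbolic, a torus knot exterior, a cable space or a composing space [Bu]. The piece containing the boundary is called *outermost*.

Write C_{r,s}(J) for the cable of J with winding number s ≥ 2. Its cable space has fibre slope rs on the outer torus and r/s on ∂E(J). The exterior of T_{r,s} has fibre slope rs. A composing space has no exceptional fibres, and its fibres are meridians on every boundary torus.

These fibrations are unique up to isotopy. So is a fibration with one exceptional fibre over a planar surface with at least two boundary components. A manifold has at most one fibration over a disc with two exceptional fibres, up to isotopy.

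By Schubert's inequality, a companion with nonzero winding number has genus at most that of the satellite. Also 2g(C_{r,s}(J)) = 2s·g(J) + (|r|−1)(s−1). Hence a nontrivial (r,s) torus knot or cable knot of genus at most g satisfies

$$|r|,\ s\le 2g+1,\qquad |rs|\le 4g+2.\tag{2}$$

**(T4)** Let K be nontrivial. If K = C_{r,t}(K₀) with K₀ nontrivial and |p − qrt| = 1, then S³_K(p/q) ≅ S³_{K₀}(p/(qt²)) [G]. Otherwise put K₀ = K and t = 1. Suppose either that q ≥ 3, or that K is prime with |p/q| > 4g(K) + 4 and |p| > 6√3(2g(K) − 1). Then the JSJ decomposition of S³_K(p/q) is that of E(K₀), with the outermost piece filled along p/(qt²). See [S, Proposition 3.6] and [M3, §2].

**(T5)** Suppose S³_K(p/q) ≅ S³_{K′}(p/q) and |p| ≥ 12 + 4q² + 4q·g(K). Then g(K′) = g(K) in each of the following cases ([M1, Theorems 1.7 and 1.8], [M3]):

* q ≥ 3;
* q = 2 and K has thin knot Floer homology;
* p > 0 and K is an L-space knot.

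All hyperbolic 3-manifolds below are orientable and have finite volume. For a slope σ on a boundary torus T, let l(σ) be its length on the maximal horocusp at T. Let A be the area of the boundary of this horocusp, and put L(σ) = l(σ)/√A.

**(H1)** We have l(σ) ≥ 1 and l(σ)l(τ) ≥ A·Δ(σ,τ). Moreover A ≥ 2√3 [GHMTY, Theorem 1.2].

**(H2)** Filling along slopes of length greater than 6 on disjoint horocusps gives a hyperbolic manifold ([A, L1] and geometrisation). In particular, if the outermost piece of a knot exterior is hyperbolic, then the meridian has l(μ) ≤ 6.

**(H3)** If L(σ) ≥ 10.2, then the filling along σ is hyperbolic, and its core is isotopic to a geodesic of length less than 2π/(L(σ)² − 28.78) [FPS, Theorem 5.17 and Corollary 6.13]. See [SW, §2] for this form, in which other cusps may remain unfilled.

**(H4)** Distinct simple closed geodesics c, c′ of length at most 0.0735 are disjoint, since 0.104 is a Margulis number [Me]. In the complete hyperbolic structure on the complement of c′, the curve c is isotopic to a geodesic of at most 1.9793 times its original length [FPS, Corollary 7.20].

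## 3. An area estimate

**Lemma 1.** Shrink a maximal horocusp so that lengths on its boundary are divided by 1.003. The resulting horocusp misses every closed geodesic of length less than 0.14.

*Proof.* Lift the open maximal horocusp to H = {height > 1} in upper half-space. A lift of the geodesic is a semicircle of some radius R. If R > 1, it meets H in a segment of length 2 arccosh R. The covering translation along this lift moves H off itself, so 2 arccosh R < 0.14. Thus R < cosh 0.07 < 1.003. ∎

For a compact surface S, let χ₋(S) be the sum of max{0, −χ} over its components.

**Lemma 2.** Let Y be hyperbolic, T a boundary torus, and C an embedded open horocusp at T. Let ‖·‖ be the Euclidean norm on H₁(T) given by ∂C. Let f: S → Y be a map of a compact oriented surface such that each boundary curve

1. maps into T, or
2. maps to an essential loop in another boundary torus, or
3. is freely homotopic to a nonzero power of a closed geodesic that misses C.

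Call curves of the first kind *T-curves*, and let b ∈ H₁(T) be the sum of their classes.

**(a)** We have ‖b‖ ≤ 6χ₋(S).

**(b)** Let γ be a slope on T with ‖γ‖ > 6 such that the filling core has infinite order in π₁Y(γ). Form Ŝ from S by capping off every T-curve whose class lies in ℤγ. Then (1 − 6/‖γ‖)‖b‖ ≤ 6χ₋(Ŝ).

*Proof.* In (a), put Λ = 0 and Ŷ = Y. In (b), put Λ = ℤγ and Ŷ = Y(γ). Call a T-curve *filled* if its class lies in Λ, or equivalently if it is null-homotopic in Ŷ. In both cases let Ŝ be S with the filled curves capped off. Then f extends to a map Ŝ → Ŷ.

*Step 1: simplification.* A component with χ ≥ 0 contributes zero to b. For an annulus, this holds because an essential loop in T is not freely homotopic to a loop of kind 2 or 3, and loops in T that are freely homotopic in Y are homotopic in T. We discard such components whenever they occur, along with components that have no T-curve. On the others we perform two moves.

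The first move caps off a null-homotopic T-curve. This changes neither b nor Ŝ.

The second move applies to an essential embedded arc α, with both ends on T-curves, whose image is homotopic into T rel endpoints. Homotope a neighbourhood of α into T and cut S along α. This preserves b. It does not increase χ₋(Ŝ), by the following three cases.

* If α joins distinct curves and at least one is filled, then Ŝ is unchanged up to homeomorphism.
* If both ends lie on unfilled curves, then Ŝ is cut along an arc, and some boundary curves may then be capped.
* If both ends lie on the same filled curve, then α closes up across the cap to a simple closed curve in Ŝ. The surface Ŝ is cut along this curve, and both or neither of the new boundary curves are capped. This could increase χ₋ only if the curve bounded a disc in Ŝ and the new curves were left uncapped. But if it bounds a disc, the new curves are null-homotopic in Ŷ, so they are capped.

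Each move lowers χ₋(S), so the process stops. If S is then empty, b = 0 and we are done. Otherwise every component has χ < 0 and has a T-curve, the classes β₁, …, βₙ of the T-curves are nonzero, and no arc α as above exists.

*Step 2: we show that Σ‖βᵢ‖ ≤ −6χ(S).* We may treat one component at a time. Regard the boundary curves as punctures. Choose an ideal triangulation in which every puncture of kind 2 or 3 lies inside a self-folded triangle based at a T-puncture. Then every edge has an end at a T-puncture.

In the universal cover, send each ideal vertex equivariantly to a fixed point of the corresponding boundary holonomy. The two ends of an edge go to distinct points. For an edge between T-punctures, this follows from Step 1. For other edges, it holds because a parabolic point of T is fixed by no loxodromic element and belongs to no other cusp.

Straightening the triangles gives a pleated surface, spun around the geodesics of kind 3. Its completion is a hyperbolic surface Σ of area −2πχ(S), with a 1-Lipschitz map to the interior of Y. Punctures of kinds 1 and 2 become cusps. Those of kind 3 become geodesic boundary components, which map to the given closed geodesics.

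The universal cover of Σ is a convex subset of ℍ². Let v be a lift of a T-cusp, and let H_v be the corresponding horoball above C. Near v, the Busemann function of H_v pulls back to a Busemann function at v, because the triangles at v map to vertical triangles. Let B_v ⊂ ℍ² be the open horodisc whose level matches that of H_v.

Applying the Lipschitz property along rays to v shows that every point of the cover lying in B_v maps into H_v. Since ∂Σ maps outside C, the horodisc B_v misses the boundary of the cover, and so lies inside it. Comparing horocycles far out in the cusp shows that B_v, modulo its stabiliser, has boundary length at least the corresponding ‖βᵢ‖. Its area equals this boundary length.

The horodiscs B_v are pairwise disjoint. If not, shrink them at equal rates until they have disjoint interiors and two of them, at v and v′, are tangent. The geodesic from v to v′ projects to an embedded essential arc. The point of tangency maps into H_v ∩ H_{v′}, so H_v = H_{v′} and the arc is homotopic into T. This contradicts Step 1.

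So Σ contains disjoint embedded cusp neighbourhoods of total area at least Σ‖βᵢ‖. Böröczky's horodisc packing bound [Bö], applied to the double of Σ when ∂Σ ≠ ∅, shows that this area is at most (3/π)(−2πχ(S)) = −6χ(S).

*Step 3.* Let m be the number of filled curves. Step 2 gives

$$\sum\|\beta_i\|-6m\le -6\chi(\hat S)\le 6\chi_-(\hat S).$$

In (a), m = 0. In (b), each filled curve has ‖βᵢ‖ ≥ ‖γ‖, so ‖βᵢ‖ − 6 ≥ (1 − 6/‖γ‖)‖βᵢ‖. Both statements now follow from the triangle inequality. ∎

## 4. Proof of Theorem A

We prove the following statement. Its second half is an explicit version, uniform in K, of a theorem in [M3, §2].

**Theorem 3.** Let K have genus g ≥ 1, and suppose S³_K(p/q) ≅ S³_{K′}(p/q). Then K = K′ under either hypothesis:

* **(Q)** |p| ≥ 2 and q ≥ max{35, 21g};
* **(P)** |p| ≥ 12(q+5)g and g(K′) ≤ g, with both knots prime if q = 1.

Hypothesis (Q) gives Theorem A(a). Hypothesis (P) and (T5) give Theorem A(b) and its two extensions. In the L-space case, the surgery is an L-space because p/q ≥ 2g − 1. So both knots are L-space knots, and both are prime by [K].

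### 4.1. Set-up

By (T1), we may assume that both knots are nontrivial and prime. Identify the two surgeries with one oriented manifold M.

Take K₀ and t as in (T4), and put Q = qt². Let Y be the outermost piece of E(K₀), let γ be the slope p/Q, and let Z = Y(γ), with filling core c. Note that g(K₀) ≤ g. Define K₀′, t′, Q′, Y′, γ′, Z′ and c′ from K′ in the same way. By (T4), we may arrange that Z and Z′ are pieces of a single JSJ decomposition of M.

**It suffices to prove K₀ = K₀′.** Indeed, (T2) then gives t = t′. If t > 1, then q ≥ 35 (see below), and |p − qrt| = 1 determines r. So K = K′. In particular, by (T2), we are done if c and c′ are isotopic.

If Y is Seifert fibred, so is Z, and c is a fibre of some order d. For a composing space, d = Q. For an (r,s) torus knot or cable, d = |p − Qrs|. Define d′ in the same way. By (2),

$$\text{under (P):}\qquad t=t'=1,\quad\text{and}\quad d,\ d'>60g\ \text{ whenever defined.}\tag{3}$$

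If Y is hyperbolic, we claim that

$$l(\gamma)>12.1\,g,\qquad L(\gamma)^2\ge 35^2/(6\sqrt3).\tag{4}$$

The same claim, with the same proof, holds for Y′ and γ′.

Under (Q), (H1) and (H2) give

$$l(\gamma)\ge q/\sqrt3,\qquad L(\gamma)^2\ge q^2/(6\sqrt3),\tag{5}$$

which implies (4).

To treat (P), and for later use, let F be a minimal genus Seifert surface for K₀. Isotope it to meet the JSJ tori in essential curves. None of the resulting subsurfaces is a disc, so

$$\chi_-(F\cap W)\le 2g-1\quad\text{for each JSJ piece }W\text{ of }M.\tag{6}$$

Lemma 2(a), applied to F ∩ Y, gives l(λ) ≤ 6(2g − 1) for the longitude λ. Under (P), therefore,

$$l(\gamma)\ge |p|-6q(2g-1)>60g,\qquad L(\gamma)\ge\frac{|p|}{L(\lambda)}\ge\frac{72g}{(2g-1)\sqrt{6\sqrt3}}.$$

This proves (4).

By (4) and (H3), if Y is hyperbolic then so is Z, and we may take c to be a geodesic of length less than 0.0706. The same applies to Y′.

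Finally, c′ generates H₁(M) = ℤ/p, because H₁(E(K₀′), ∂E(K₀′)) = 0. Whenever c′ lies in E(K₀) ⊂ S³, its linking number k with K₀ is therefore coprime to p. Since |p| ≥ 2,

$$k\neq0.\tag{7}$$

We now consider the possible types of Y′.

### 4.2. Y′ is hyperbolic

If Z ≠ Z′, then c′ lies in E(K₀), and ∂F lies outside Z′.

If Z = Z′, then Y is also hyperbolic, and c and c′ are short geodesics in Z. We are done if they coincide, so assume that they do not. By (H4) they are disjoint, and we may choose their tubular neighbourhoods to be disjoint. Again c′ lies in E(K₀). Also by (H4), c is isotopic in Y′ to a geodesic of length less than 0.14. The curve ∂F is freely homotopic in Y′ to the ±p-th power of this geodesic.

In either case, make F transverse to c′, and let S = F ∩ Y′. Let C be the horocusp of Lemma 1 at the cusp of Y′ corresponding to c′. Then S satisfies the hypotheses of Lemma 2, with b = ±kγ′ and Ŝ = F ∩ Z′. By (4), ‖γ′‖ > 12.1g/1.003 > 12g. But Lemma 2(b) and (6) give

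$$|k|\,(\|\gamma'\|-6)\le 6(2g-1).$$

By (7), this forces ‖γ′‖ ≤ 12g, a contradiction.

### 4.3. Y or Y′ is a composing space

This argument does not use the genus, so by symmetry we may assume that Y′ is a composing space. By (3) and primeness, we are under (Q). So Z′ has at least two boundary components and exactly one exceptional fibre, namely c′. Each component of the complement of Z′ in M is a nontrivial knot exterior whose meridian is the fibre slope.

If Z = Z′, then Y is also a composing space. Both c and c′ are the exceptional fibre, so they are isotopic.

If Z ≠ Z′, then Z′ is a JSJ piece of E(K₀), and must be a cable space. One of its complementary components is then the exterior of the companion, on which the fibre slope is not meridional. This contradicts the uniqueness of meridians in (T2).

### 4.4. Y′ is a torus knot exterior

Now M = Z′ = Z is Seifert fibred, so K₀ is also a torus knot. Write K₀ = T_{ηa,b} and K₀′ = T_{η′a′,b′}, where a, b, a′, b′ ≥ 2 and η, η′ = ±1. Then

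$$d=|p-\eta Qab|,\qquad d'=|p-\eta'Q'a'b'|.$$

By [Mos], M is a lens space exactly when d = 1. Otherwise M fibres over S² with three exceptional fibres, and it determines the multiset {a,b,d} of their orders.

**Suppose d = d′.** The integers p − ηQab and p − η′Q′a′b′ are then equal. Under (P), this is because both have the sign of p. Under (Q), if they were opposite then q would divide 2p. Thus ηQab = η′Q′a′b′, and in particular η = η′.

If d ≥ 2, then {a,b} = {a′,b′}, and we are done.

If d = 1, then t = 1. Otherwise |p − qrt| = 1 = |p − ηqt²ab| would force r = ηtab, contrary to gcd(r,t) = 1. Similarly t′ = 1, so ab = a′b′. By the Casson–Walker surgery formula [BL], the normalised Alexander polynomials of K and K′ have the same second derivative at 1. That is,

$$(a^2-1)(b^2-1)=(a'^2-1)(b'^2-1).$$

Together with ab = a′b′, this gives {a,b} = {a′,b′}.

**Suppose d ≠ d′.** Then M is not a lens space. After relabelling, d′ = a and {a′,b′} = {b,d}. Since a ≤ 2g + 1, (3) excludes (P), so we are under (Q).

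We have p ≡ ±a mod q. If t > 1, then also p ≡ ±1 mod q, which is impossible since 2 ≤ a < q − 1. Hence t = 1. Comparing p = ηqab ± d with p = η′qt′²bd ± a gives

$$qb\,(\eta a-\eta't'^2d)=\pm a\pm d\ \ne\ 0.$$

So qb ≤ a + d and qb(d − a) ≤ a + d. The second inequality gives d ≤ 2a. The first then gives q ≤ 3a ≤ 6g + 3, contrary to (Q).

### 4.5. Y′ is a cable space and Y is not a composing space

Write K₀′ = C_{r′,s′}(J′). Then M = Z′ ∪_T E(J′), where Z′ fibres over a disc with exceptional fibres of orders s′ and d′.

**Suppose Z = Z′.** Then K₀ = C_{r,s}(J) with E(J) = E(J′). By (T2), J = J′ and the slope coordinates on T agree. The fibration of Z over the disc is unique, so r/s = r′/s′. Hence K₀ = K₀′.

**Suppose Z ≠ Z′.** Then Z′ is a JSJ piece of E(K₀), so it is the exterior of a companion J = T_{±s′,d′} of K₀. Let w be the winding number of K₀ about J. Since c′ ⊂ E(J), the number w divides k, and so w ≠ 0 by (7). By (T3), d′ ≤ 2g + 1. So (3) excludes (P), and we are under (Q).

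The torus T bounds the knot exteriors E(J) and E(J′) on its two sides. Let (μ,λ) and (μ′,λ′) be their meridians and longitudes. The slope λ is null-homologous in Z′.

By [G, Lemma 3.3], H₁(Z′) = ℤ ⊕ ℤ/gcd(p,s′). Since Z′ is a knot exterior, gcd(p,s′) = 1. The same lemma then gives λ = ±(pμ′ + Q′s′²λ′). Hence

$$\Delta(\mu',\lambda)=Q's'^2\ge4q.\tag{8}$$

Let W be the JSJ piece of M adjacent to Z′. It is the outermost piece of E(J′). It is also either a piece of E(K₀) or the filled piece Z. There are three possibilities.

*(i) W is hyperbolic.* By (H2), l(μ′) ≤ 6 in W. The boundary of F ∩ W has total class ±wλ on T. Apply Lemma 2(a) with the horocusp of Lemma 1. This is allowed even if W = Z, since ∂F is then homotopic to a nonzero power of the short geodesic c. By (6), we get l(λ) ≤ 1.003·6(2g − 1). So (H1) gives

$$\Delta(\mu',\lambda)\le \frac{6\cdot1.003\cdot6(2g-1)}{2\sqrt3}<21g,$$

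contrary to (8).

*(ii) W is a composing space of E(K₀).* Then W is also a composing space of E(J′). Its fibre slope on T equals both μ and μ′. So Δ(μ′,λ) = 1, contrary to (8).

*(iii) W is the cable space of a knot C_{r,s}(J), or the filling Z of such a space.* The knot C_{r,s}(J) is either K₀ or a companion of K₀ with nonzero winding number. So |r| ≤ 2g + 1.

The fibre slope of W on T is h = rμ + sλ. As the outermost piece of E(J′), W is a cable space or a torus knot exterior, so Δ(h,μ′) = 1.

Let f be the fibre slope of Z′. Then Δ(f,μ′) = s′ and Δ(f,λ) = s′d′. Also f ≠ h, because f is integral in the coordinates (μ,λ) and h is not. The Plücker relation for four vectors in ℤ² gives

$$\Delta(f,h)\,\Delta(\mu',\lambda)\le\Delta(f,\mu')\,\Delta(h,\lambda)+\Delta(f,\lambda)\,\Delta(h,\mu')=s'(|r|+d').$$

By (8), Q′s′ ≤ |r| + d′ ≤ 4g + 2, contrary to (Q).

This completes the proof of Theorem 3, and so of Theorem A. ∎

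## 5. Proof of Theorem B

Let K be hyperbolic and q ≥ q₀ ≥ 35. Suppose that M = S³_K(p/q) ≅ S³_{K′}(p/q) with K′ ≠ K. We use the notation of §4.1. The reduction to K₀ = K₀′ and the estimate (5) need only q ≥ 35.

By (5) and (H3), M is hyperbolic, so K₀′ is hyperbolic too. The cores c and c′ are distinct geodesics of length less than ε(q)/1.9793. By (H4), c′ is isotopic in E(K) to a simple closed geodesic δ of length less than ε(q) ≤ ε(q₀). We show that a given δ arises in this way from at most 68 slopes p/q.

Let N be the exterior of the link K ∪ δ in S³. It is hyperbolic, being the exterior of the geodesic link c ∪ c′ in M. Let μ′ be the meridian of K₀′, regarded as a slope on the torus around δ. Filling N along γ = p/q and μ′ gives S³.

**One of the two slopes is short.** Let C′ be the maximal horocusp of N at δ. Let C be the horocusp at K on which the shortest slope has length 1. It is embedded by (H1), and its boundary has area at least √3/2.

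The horocusps C and C′ have disjoint interiors. To see this, lift C to {height > 1}. A horoball above C′ meeting this set would have diameter greater than 1, and so would overlap its image under a unit translation.

By (H2), either γ has length at most 6 on C, or μ′ has length at most 6 on C′. Slopes of length at most 6 on C have pairwise distance at most 36/(√3/2) < 43. As in [A], they define distinct points of the projective line over 𝔽₄₃, so there are at most 44 of them. On C′ the distances are at most 36/(2√3) < 11, so there are at most 12.

Since 68 = 44 + 2·12, it remains to show that each μ′ arises from at most two slopes p/q.

**The numerator is determined by μ′ and q.** Let μ_δ and λ_δ be the meridian and longitude of δ ⊂ S³, and let k = lk(K,δ). Then μ_δ = ±γ′, so we can write μ′ = aμ_δ + Q′λ_δ. Thus μ′ determines a and Q′.

As in §4.1, gcd(k,p) = 1. So the class qk²μ_δ + pλ_δ is primitive, and it vanishes in H₁(N(γ)). The longitude of K₀′ is therefore

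$$\lambda'=e\,(qk^2\mu_\delta+p\lambda_\delta),\qquad e=ap-qQ'k^2=\pm1.$$

The sign is chosen so that (μ′,λ′) and (μ_δ,λ_δ) have the same orientation. It follows that μ_δ = epμ′ − Q′λ′. This slope is p/Q′, so e = −1. Hence

$$ap=qQ'k^2-1.\tag{9}$$

Since a is coprime to Q′ ≥ 35, it is nonzero. So (9) determines p from q.

**There are at most two denominators.** If t′ = 1, then q = Q′. If t′ > 1, then Q′ = qt′² and p = qrt′ + η, where η = ±1 and gcd(r,t′) = 1. Thus gcd(p − η, Q′) = qt′. By (9), ap ≡ −1 mod Q′, and so

$$\gcd(a+\eta,\ Q')=qt'.$$

Therefore η determines t′ and q.

The two signs η cannot both occur. If they did, we would have divisors D₊ and D₋ of Q′, dividing a + 1 and a − 1 respectively. Each would have square at least 35Q′, because (qt′)² = qQ′. Then

$$2\ge\gcd(D_+,D_-)\ge D_+D_-/Q'\ge35,$$

which is absurd. This proves the first assertion of Theorem B.

**The volume bound.** By [CS], 0.292 is a Margulis number for S³∖K. So distinct simple closed geodesics of length less than 0.14 lie in distinct tubes of the 0.292-thin part. Each such tube contains a point of injectivity radius exactly 0.07. The ball of radius 0.07 about this point lies in the tube and has volume greater than 1/700. Thus there are at most 700·vol(S³∖K) such geodesics, and 68·700 < 50000. ∎

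## 6. Proof of Theorem C

We use the classical construction by surgery on a link with two unknotted components, due to Lickorish and Brakes (see [Br]). Consider the braids

$$\alpha=\sigma_3^{5}\sigma_1\sigma_2\sigma_3^{-6}\in B_4,\qquad \beta=\alpha\sigma_4\in B_5.$$

Let 𝓛 = A ∪ B, where A is the closure of β and B is its axis. Since α is conjugate to σ₁σ₂σ₃⁻¹, the component A is unknotted. The linking number is 5.

**The link 𝓛 is hyperbolic.** The braid β permutes its strands cyclically. A reducing system would divide the five punctures into equal blocks of size between 2 and 4, so β is irreducible. Periodic 5-braids have exponent sum divisible by 4 or 5, whereas β has exponent sum 2. So β is pseudo-Anosov, and 𝓛 is hyperbolic by Thurston's theorem on mapping tori.

**Its Alexander polynomial has different breadths in its two variables.** By [Mor], this polynomial is det(I − xR(t)) up to units, where R(t) is the reduced Burau matrix of β. Its breadth in x is 4.

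Let U be the unreduced Burau representation, in which σᵢ acts by the block with rows (1 − t, t) and (1, 0). The lower right entry of the j-th power of this block is v_j = (t + (−t)^j)/(1 + t). Direct multiplication gives U(α)₄₄ = v₅v₋₆, and so

$$\operatorname{tr}R=\operatorname{tr}U(\beta)-1=\operatorname{tr}U(\alpha)-t\,v_5v_{-6}-1.$$

Here tr U(α) = tr U(σ₁σ₂σ₃⁻¹) has top degree at most 2, while t·v₅v₋₆ has top degree 5. Thus det(I − xR) contains the monomials 1 and xt⁵, and its breadth in t is at least 5.

**The knots.** Let Kₙ be the image of A after −1/n surgery on B. Let Kₙ′ be the image of B after −1/n surgery on A. The manifold obtained by −1/n surgery on both components of 𝓛 is the (25n − 1/n)-surgery on each of Kₙ and Kₙ′.

The knot Kₙ is the closure of a 5-braid with 20n + 14 crossings. So Seifert's algorithm gives g(Kₙ) ≤ 10n + 5. By Thurston's Dehn filling theorem, for large n both knots are hyperbolic, and in each exterior the filling core is the unique shortest geodesic.

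Suppose that Kₙ = Kₙ′ for infinitely many n. For each large such n, Mostow rigidity gives a homeomorphism of the exteriors that matches the cores. It restricts to a self-homeomorphism of the exterior of 𝓛 with

$$\mu_A\mapsto\pm\mu_B,\qquad \mu_B-n\lambda_B\mapsto\pm(\mu_A-n\lambda_A).$$

Since 𝓛 is hyperbolic, its exterior has only finitely many self-homeomorphisms up to homotopy. So the same map, with the same signs, occurs for two values of n. That map also sends μ_B to ±μ_A. The Alexander polynomial of 𝓛 then has equal breadths in its two variables, a contradiction. Hence Kₙ ≠ Kₙ′ for all large n. ∎

## References

* [A] I. Agol, *Bounds on exceptional Dehn filling*, Geom. Topol. 4 (2000).
* [BL] S. Boyer and D. Lines, *Surgery formulae for Casson's invariant and extensions to homology lens spaces*, J. Reine Angew. Math. 405 (1990).
* [Bö] K. Böröczky, *Packing of spheres in spaces of constant curvature*, Acta Math. Acad. Sci. Hungar. 32 (1978).
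* [Br] W. R. Brakes, *Manifolds with multiple knot-surgery descriptions*, Math. Proc. Cambridge Philos. Soc. 87 (1980).
* [Bu] R. Budney, *JSJ-decompositions of knot and link complements in S³*, Enseign. Math. 52 (2006).
* [CS] M. Culler and P. Shalen, *Margulis numbers for Haken manifolds*, Israel J. Math. 190 (2012).
* [FPS] D. Futer, J. Purcell and S. Schleimer, *Effective bilipschitz bounds on drilling and filling*, Geom. Topol. 26 (2022).
* [G] C. Gordon, *Dehn surgery and satellite knots*, Trans. Amer. Math. Soc. 275 (1983).
* [GHMTY] D. Gabai, R. Haraway, R. Meyerhoff, N. Thurston and A. Yarmola, *Hyperbolic 3-manifolds of low cusp volume*, arXiv:2109.14570.
* [GL] C. Gordon and J. Luecke, *Knots are determined by their complements*, J. Amer. Math. Soc. 2 (1989).
* [K] D. Krcatovich, *The reduced knot Floer complex*, Topology Appl. 194 (2015).
* [KMOS] P. Kronheimer, T. Mrowka, P. Ozsváth and Z. Szabó, *Monopoles and lens space surgeries*, Ann. of Math. 165 (2007).
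* [L1] M. Lackenby, *Word hyperbolic Dehn surgery*, Invent. Math. 140 (2000).
* [L2] M. Lackenby, *Every knot has characterising slopes*, Math. Ann. 374 (2019).
* [M1] D. McCoy, *Non-integer characterizing slopes for torus knots*, arXiv:1610.03283.
* [M2] D. McCoy, *On the characterising slopes of hyperbolic knots*, arXiv:1807.11099.
* [M3] D. McCoy, *Non-integer characterizing slopes and knot Floer homology*, arXiv:2309.01789.
* [Me] R. Meyerhoff, *A lower bound for the volume of hyperbolic 3-manifolds*, Canad. J. Math. 39 (1987).
* [Mor] H. Morton, *Exchangeable braids*, in London Math. Soc. Lecture Note Ser. 95 (1985).
* [Mos] L. Moser, *Elementary surgery along a torus knot*, Pacific J. Math. 38 (1971).
* [NW] Y. Ni and Z. Wu, *Cosmetic surgeries on knots in S³*, J. Reine Angew. Math. 706 (2015).
* [S] P. Sorya, *Characterizing slopes for satellite knots*, Adv. Math. 450 (2024).
* [SW] P. Sorya and L. Wakelin, *Effective bounds on characterising slopes for all knots*, arXiv:2410.24209.
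* [W] L. Wakelin, *Characterising slopes for hyperbolic knots and Whitehead doubles*, Algebr. Geom. Topol. 26 (2026), 625–657.
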